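# Finite-Size Drude Weight of the Heisenberg Ring at High Temperatures: a Transfer Matrix Approach to the Logarithmic Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin transport in the isotropic spin-1/2 Heisenberg ring of $N$ sites at infinite temperature. The time-dependent diffusion constant of a finite ring ultimately grows linearly, and the slope $D_N$ is the Drude weight found by exact diagonalization. We prove that $D_N=(4/9+o(1))\,J^2\ln N/N$. Our approach is based on a connection between the current of an eigenstate and a resistor network formed by the real zeros of the fused transfer matrices. It uses neither the string hypothesis nor a hydrodynamic assumption. We also show that, to leading order, the conserved part of the current is the total magnetization times an explicit combination of quasi-local charges.

## I. Introduction

Steinigeweg and Gemmer [1] analyzed transport in spin chains through a time-dependent diffusion constant ${\cal D}(t)$ evaluated on finite rings. In their data a plateau signals diffusion, and it ends where the linear growth $D_Nt$ takes over. For the pure Heisenberg chain they found no plateau up to $N=20$. They left open whether $D_N$ vanishes or tends to the value $0.025J^2$ extrapolated in Ref. [2]. The size dependence of $D_N$ has been debated for a long time [3–5].

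Two lines of later work are relevant here. The first is based on the string hypothesis. Carmelo, Prosen and Campbell argued that the Drude weight vanishes [6]. Generalized hydrodynamics predicts that it behaves as $m^2\ln(1/m)$ at a small magnetization density $m$ [7]. Inserting $m^2\sim1/N$ suggests a law $\ln N/N$, but this is a heuristic argument.

The second line is rigorous and concerns the infinite chain. Takasan [8] proved that the spatial variance grows as $t^{4/3+o(1)}$, and cites two public manuscripts which report this growth including its prefactor. In these results $N\to\infty$ is taken first. A ring is guaranteed to imitate the infinite chain only for $t\lesssim N$, so they yield $D_N\le N^{-2/3+o(1)}$. From below, the Mazur inequality for the product of magnetization and energy current gives $D_N\gtrsim1/N$ [9]. To our knowledge, not even the order of $D_N$ has been established.

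In the present paper we determine the order and the constant. Sec. II states the result, and Sec. III analyzes an auxiliary spin which is moved along the chain. In Sec. IV we show that the magnetization stored in this spin is essentially fixed by the total magnetization. Sec. V derives the network, Sec. VI evaluates the current, and Sec. VII concludes.

Several ideas are borrowed. The quasi-local charges are those of Ref. [10]. The identification of transfer matrix zeros with Bethe holes goes back to Refs. [11], and the use of a flux to Refs. [12]. Averaging over repeated conjugations by transfer matrices, as in Sec. IV, is used for the spin current in Ref. [8] and in work cited there.

## II. Connection between Drude Weight and Transfer Matrices

Sec. II A contains the result, and Sec. II B the setting of its proof. A reader interested only in the consequences may continue with Sec. VII.

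### A. Drude Weight

We consider the periodic chain

$$H=\frac J4\sum_{x=1}^N\boldsymbol\sigma_x\cdot\boldsymbol\sigma_{x+1},\qquad M=\frac12\sum_x\sigma^z_x=Nm .$$

The spin current is $J{\cal J}/4$, where ${\cal J}=\sum_xj_x$ and $j_x=(\boldsymbol\sigma_x\times\boldsymbol\sigma_{x+1})^z$. Let $\langle\cdot\rangle$ be the normalized trace and $\|X\|^2=\langle X^\dagger X\rangle$. In the normalization of Ref. [1],

$${\cal D}(t)=\frac{J^2}{4N}\int_0^t dt'\,\langle{\cal J}(t'){\cal J}\rangle,\qquad D_N=\lim_{t\to\infty}\frac{{\cal D}(t)}t .$$

**Theorem.** *As $N\to\infty$,*

$$D_N=\Big(\frac49+o(1)\Big)J^2\,\frac{\ln N}{N}.\tag{1}$$

*The time average of ${\cal J}$ equals $M{\cal V}$ up to an error of norm $o(\sqrt{\ln N})$, where ${\cal V}$ is the linear combination of quasi-local charges in Eq. (24).*

### B. Twisted Transfer Matrices

Let $\mathbf S$ be an auxiliary spin of size $S=s/2$, with $s=0,1,2,\dots$, and

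$$T_s(z;\phi)={\rm tr}_{\rm aux}\big[e^{i\phi S^z}(z+i\boldsymbol\sigma_N\cdot\mathbf S)\cdots(z+i\boldsymbol\sigma_1\cdot\mathbf S)\big].$$

We use the following standard facts [13]. At fixed real $\phi$ the $T_s$ commute with each other, with $M$, and with the Hamiltonian $H(\phi)$ twisted at one bond. They satisfy $T_s(z)^\dagger=T_s(\bar z)$, and $T_1(i/2;0)$ is proportional to the shift. With $a=(s+1)/2$, they obey the fusion relation

$$T_s(z+\tfrac i2)\,T_s(z-\tfrac i2)=(z^2+a^2)^N[1+Y_s(z)],\qquad Y_s=\frac{T_{s-1}T_{s+1}}{(z^2+a^2)^N}.\tag{2}$$

By Rellich's theorem, applied to a generic Hermitian combination, there is a joint orthonormal eigenbasis $|\alpha;\phi\rangle$ which is analytic in $\phi$. From now on $\phi=0$. We write $\bar X=\langle\alpha|X|\alpha\rangle$ and draw $\alpha$ uniformly at random, with expectation $\mathbb E$ and norms $\|\cdot\|_p$. Commuting operators are identified with their eigenvalues.

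For $\alpha\ne\alpha'$ we have $\langle\alpha'|\partial_\phi H|\alpha\rangle=(E_\alpha-E_{\alpha'})\langle\alpha'|\partial_\phi\alpha\rangle$. Here $\partial_\phi H$ is proportional to one bond current, and two bond currents differ by a commutator with $H$. Hence ${\cal J}$ has no off-diagonal elements between degenerate basis states. Its time average is therefore its diagonal part, and

$$D_N=\frac{J^2}{4N}\,\mathbb E\,\bar{\cal J}^2 .\tag{3}$$

We call an operator *anchored* at $x$ if all its Pauli strings have their rightmost nontrivial factor at $x$. If it is supported on fewer than $N/2$ consecutive sites, its translates are orthogonal. They all have the same diagonal, so

$$\|\bar X\|_2\le\|X\|/\sqrt N .\tag{4}$$

For $s\ge1$ and a spectral parameter $\lambda$ we put

$$\rho=\lambda^2+a^2,\qquad \xi=\rho^2/a^2\ge\rho,\qquad \xi_*=\frac N{C_0\ln N}.$$

In estimates, $\rho$ and $\xi$ are evaluated at ${\rm Re}\,\lambda$. The symbols $\lesssim$, $\asymp$, $c$, $C$ refer to constants independent of $N,s,\lambda$.

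"The region" means $\xi\le\kappa\xi_*$, where $\kappa$ is a large constant which we decrease finitely many times. Changing $s$ by one, or $\lambda$ by $N^{1/5}$, leads from such a region at most into a slightly larger one of the same form. The sign $\approx$ denotes a *negligible* error $O(N^{-A})$, where $A$ can be made as large as needed by the choice of $C_0$.

## III. Auxiliary Spin along the Chain

### A. Loss of Memory

The gate

$$R_x=\rho^{-1/2}\big(\lambda+\tfrac i2+i\boldsymbol\sigma_x\cdot\mathbf S\big)$$

is unitary for real $\lambda$, since $(\frac12+\boldsymbol\sigma\cdot\mathbf S)^2=a^2$. Conjugation by $R_0R_{-1}R_{-2}\cdots$ passes the sites from right to left.

We decompose operators on the auxiliary space into spherical tensors of *rank* $\ell\le s$, and set $c_\ell=\ell(\ell+1)$. The *weight* of a Pauli string is its number of nontrivial factors. Mean rank and mean weight refer to the squared norms of the components.

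Let $\mathbf L=[\mathbf S,\cdot\,]$ and $\mathbf B=\{\mathbf S,\cdot\,\}$. If $X$ has rank $\ell$ and is trivial on the site to be passed, multiplication gives

$$R^{-1}XR=\Big(1-\frac{c_\ell}{2\rho}\Big)X-\frac i\rho\,\boldsymbol\sigma\cdot\Big(\lambda\mathbf L+\frac12\mathbf B\times\mathbf L\Big)X .\tag{5}$$

The operator $\mathbf B$ changes the rank by $\pm1$. Moreover $\mathbf B^2=4a^2-1-\mathbf L^2$ and $\mathbf B\times\mathbf L=i\mathbf B-\frac i2[\mathbf L^2,\mathbf B]$. Together with unitarity at real $\lambda$, these identities fix the fractions of $\|X\|^2$ which go to the ranks $\ell\pm1$:

$$\pi_+=\frac{\ell\,c_\ell\,[4a^2-(\ell+1)^2]}{4|\rho|^2(2\ell+1)},\qquad \pi_-=\frac{(\ell+1)\,c_\ell\,[4a^2-\ell^2]}{4|\rho|^2(2\ell+1)}.$$

All fractions add up to $1+2({\rm Im}\,\lambda)^2c_\ell/|\rho|^2$. By Schur's lemma, different initial ranks do not interfere in these squared norms. Rank zero is absorbing.

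**Lemma 1.**

*(a) Let $|{\rm Im}\,\lambda|\le1/3$. Passing $n$ sites on which $X$ is trivial multiplies the mean rank by at most $e^{-cn/\xi}$. If the initial rank is at most two, the rank-zero part has norm $\lesssim\|X\|$.*

*(b) Let $\lambda$ be real. Let $\|X\|\le1$, and let $X$ have rank at most two and weight at most $P$ on the $n$ sites to be passed. Afterwards, the mean rank and the mean weight on these sites are bounded in terms of $P$ and $n/\rho$ alone.*

*(c) Let $\lambda$ be real. Let $X$ have rank at most two and no component which is trivial on all of $r$ given consecutive sites. After passing them, the component which is trivial on all of them has norm $\lesssim\sqrt{r/\rho}\,\|X\|$.*

*Proof.* (a) In one step, unit squared norm at rank $\ell$ changes the mean rank by

$$-\frac{c_\ell\,[4a^2+c_\ell-8({\rm Im}\,\lambda)^2\ell(2\ell+1)]}{4|\rho|^2(2\ell+1)}\le-\frac{\ell a^2}{18|\rho|^2}.$$

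Here we used $\ell(2\ell+1)\le c_\ell+4a^2$. The second claim follows by summing the absorbed squared norm over the steps, since $\pi_-\lesssim1/\xi$ for $\ell=1$.

(b) Let $\Lambda=1+\mathbf L^2$, and let ${\sf V}$ be the conjugation by one gate. Write $X=X_0+X_1$, with $X_0$ trivial and $X_1$ nontrivial on that site. We need three estimates.

- Since $(\ell+1)\pi_+\le\ell\pi_-$, we have $\|\Lambda^{1/2}{\sf V}X_0\|\le\|\Lambda^{1/2}X_0\|$.
- Since ${\sf V}$ is unitary and changes the rank by at most two, $\|\Lambda^{1/2}{\sf V}X_1\|\lesssim\|\Lambda^{1/2}X_1\|$.
- The cross term is the scalar product of $[\Lambda,{\sf V}]X_0$ with ${\sf V}X_1$. Since $\pi_\pm\le c_\ell/\rho$, it is $\lesssim\rho^{-1/2}\|\Lambda^{1/2}X_0\|\,\|\Lambda^{1/2}X_1\|$.

Thus

$$\|\Lambda^{1/2}{\sf V}X\|^2\le(1+1/\rho)\|\Lambda^{1/2}X_0\|^2+C\|\Lambda^{1/2}X_1\|^2 .$$

Iteration bounds the mean of $\Lambda$ by $C^{P+1}e^{n/\rho}$ at every step. By Eq. (5), the part of ${\sf V}X$ which is nontrivial on the site has squared norm at most $2\|\Lambda^{1/2}X_0\|^2/\rho+2\|X_1\|^2$. Summing over the sites bounds the mean weight.

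(c) Split $X$ according to its rightmost nontrivial site among the $r$ sites. In the component of interest, the sites to the right of it only multiply each rank by a number of modulus at most one. Making that site trivial costs a factor $C\rho^{-1/2}$, by the adjoint of Eq. (5) for the inverse gate. The remaining steps are contractions. Cauchy–Schwarz over the $r$ positions finishes the proof. ∎

We also need to close auxiliary lines. Let $e_\mu$ be an orthonormal basis of spherical tensors with $e_0=1$. Then

$${\rm tr}_{\rm aux}(X)\,{\rm tr}_{\rm aux}(X')=\sum_\mu\langle e_\mu^\dagger Xe_\mu X'\rangle_{\rm aux}.\tag{6}$$

**Lemma 2.** *Let $\vartheta=|z|^2+S(S+1)$. Let $W$ be a product of $n\ge\vartheta$ factors $\vartheta^{-1/2}(z+i\boldsymbol\sigma_x\cdot\mathbf S)$ on distinct sites, and let $X$ be trivial on these sites. Then $\|{\rm tr}_{\rm aux}WX\|\lesssim\|X\|$.*

*Proof.* Averaging $W^\dagger e_\mu W$ over the sites gives $(1-c_\ell/2\vartheta)^ne_\mu$. The operators $e_\mu e_\mu^\dagger$ of rank $\ell$ add up to $2\ell+1$. By Eq. (6) and Cauchy–Schwarz, the squared norm is therefore at most

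$$\sum_\ell(2\ell+1)\,|1-c_\ell/2\vartheta|^n\,\|X\|^2 .$$

The sum is bounded, because $1-c_\ell/2\vartheta\ge-1+1/(S+1)$. ∎

Applying Lemma 2 to $T_{s\pm1}$ gives, for real $\lambda$ and $N\ge C\rho$,

$$\mathbb E|Y_s(\lambda)|\lesssim(1-1/\xi)^{N/2}.\tag{7}$$

### B. Quasi-Local Operators and Their Fluctuations

Let ${\cal E}_r(X)=\langle W^{-1}XW\rangle_{\rm aux}$ with $W=R_{-1}\cdots R_{-r}$. Eq. (5) gives

$$R_0^{-1}S^zR_0=(1-1/\rho)S^z+\gamma\sigma_0^z+\boldsymbol\sigma_0\cdot\mathbf Z,\qquad\gamma=\frac{s(s+2)}{6\rho}.$$

Here $\mathbf Z$ is traceless, has rank at most two, and has operator norm $\lesssim a/\sqrt\rho$. With $n=\lfloor N/3\rfloor$ we define

$$K_s=\overline{{\cal E}_n(S^z)},\qquad q_s=\overline{\boldsymbol\sigma_0\cdot{\cal E}_n(\mathbf S)},\qquad\zeta_s=\rho\,\overline{\boldsymbol\sigma_0\cdot{\cal E}_n(\mathbf Z)} .$$

These are holomorphic functions of $\lambda$. We set them to zero for $s=0$. The $q_s$ are the quasi-local charges per site, and $K_s$ is the magnetization stored in the auxiliary spin.

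For $|{\rm Im}\,\lambda|\le1/3$, Eq. (4) and Lemma 1(a) give the following bounds with $p=2$:

$$\|q_s\|_p\lesssim a/\sqrt N,\qquad\|\zeta_s\|_p\lesssim a\sqrt{\rho/N}.\tag{8}$$

For real $\lambda$ they hold for every finite $p$, with Gaussian tails. Indeed, on each half of the ring the translates of the defining operators are Hermitian martingale differences. They are bounded in operator norm, since ${\cal E}_n$ is a unital positive map. The Golden–Thompson inequality then gives Azuma's bound on exponential moments, and Jensen's inequality transfers it to the diagonal.

By *interpolation* we mean the $L^p$ three-lines theorem, applied after multiplication by $e^{-(\lambda-x)^2}$ and followed by the mean value inequality. This localization is legitimate because all our bounds vary at most polynomially in ${\rm Re}\,\lambda$. For integer $x$ let

$$\epsilon_d(s,x)=\xi\,\sup\big\{|q_{s'}/\rho_{s'}|:\ s'=s,s+1,\ |{\rm Re}\,\lambda-x|\le1,\ |{\rm Im}\,\lambda|\le d\big\}.$$

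Interpolation of Eq. (8) yields

$$\|\epsilon_d\|_p\lesssim\sqrt{\xi/N}\qquad\text{if } p\ge2,\ d<2/(3p).\tag{9}$$

Now let $W$ run around the whole ring. Up to the factor $\rho^{N/2}$, the traces of $W$ and $W^{-1}$ are $T_s(\lambda+i/2)$ and $T_s(\lambda-i/2)$. Derivatives with respect to $\phi$ and $\lambda$ insert $iS^z$ and $(\lambda-i/2-i\boldsymbol\sigma_x\cdot\mathbf S)/\rho$, respectively.

We multiply the two traces by means of Eq. (6). By Lemma 1(a), the terms $\mu\neq0$ are negligible in norm throughout the region, and so is the truncation of the range to $n$. In particular, $\sum_x\boldsymbol\sigma_x\cdot{\cal E}_n(\mathbf S)$, with ${\cal E}_n$ translated to $x$, is diagonal up to a negligible error.

The errors are holomorphic in $\lambda$. We integrate them over the region and use the mean value and Markov inequalities. This gives a *good event*, whose complement has negligible probability, on which

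$$\begin{gathered}Y_s(\lambda)\approx0,\qquad K_s\approx\tfrac13s(s+2)\,m+\zeta_s,\\ \partial_\phi\ln T_s(\lambda\pm\tfrac i2)\approx\pm iK_s,\qquad \frac1N\partial_z\ln T_s(\lambda\pm\tfrac i2)\approx\frac{\lambda\mp i/2\mp iq_s}{\rho}\end{gathered}\tag{10}$$

throughout the region, for $|{\rm Im}\,\lambda|\le0.3$. The second relation follows from the recursion for $R_0^{-1}S^zR_0$ and translation invariance.

We may also require that these functions be polynomially bounded, and that $|q_s|/\rho\le c/\xi$ for real $\lambda$ with a small constant $c$. The last condition follows from the Gaussian tails on a polynomially fine grid.

## IV. Magnetization Stored in the Auxiliary Spin

We next show that $\zeta_s$ is much smaller than Eq. (8) suggests. For real $\lambda$ let $\beta=\|\zeta_s\|_2/(a\sqrt{\rho/N})$.

**Lemma 3.**

*(i) $\beta\lesssim\min\{1,(\xi\ln^4N/N)^{1/14}\}$.*

*(ii) For every fixed $\kappa'$, $\beta\to0$ uniformly on the part of the region where $\rho\le\kappa'a^2$.*

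*Proof.* Let $O=(\sqrt\rho/a)\,\boldsymbol\sigma_0\cdot{\cal E}_r(\mathbf Z)$ with $r\ge\xi$. By Lemma 1(a) and Eq. (4),

$$\beta\le\sqrt N\|\bar O\|_2+Ce^{-cr/\xi}.$$

Take a second auxiliary spin $\mathbf S'$ with the same $\lambda$ and with $a'^2\asymp N/\omega\gg r$, where $\omega$ is large. For operators on the half-line $x\le0$ define

$$\Phi X=\lim_{n\to\infty}\langle W'^{-1}XW'\rangle_{\rm aux'},\qquad W'=R'_0\cdots R'_{-n}.$$

By Lemma 1(a), $\Phi$ is an isometry. We show first that its iterates decorrelate $O$, and then that they hardly change the diagonal.

*Step 1: decorrelation.* Let ${\cal P}$ be the partial trace onto $[-r,0]$. Cyclicity of the trace gives ${\cal P}\Phi={\cal P}\Phi{\cal P}$. We claim that

$$\|{\cal P}\Phi O+O/3\|\lesssim\sqrt r/a'.\tag{11}$$

Put $\mathbf n=\mathbf S'/a'$ and $\Omega^{bc}=n^bn^c+n^cn^b-\delta^{bc}$. The components of $\mathbf n$ commute up to $O(1/a')$. To this accuracy, $\Omega$ is the rotation by $\pi$ about $\mathbf n$. Passing site 0 replaces $\boldsymbol\sigma_0$ by $\Omega\boldsymbol\sigma_0+O(\sqrt\rho/a')$.

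Let ${\sf R}=\pm1$ according to the parity of the total spin $\mathbf I=\mathbf S+\mathbf S'$. Then ${\sf R}R_xR'_x{\sf R}=R'_xR_x$. Indeed, the part of $R_xR_x'$ which is antisymmetric under exchange of the factors is proportional to $\boldsymbol\sigma_x\cdot(\mathbf S\times\mathbf S')$. This changes the total spin by one, while the symmetric part preserves it.

We may therefore exchange the two auxiliary lines on $[-r,-1]$, if we replace $\Omega\mathbf Z$ by ${\sf R}\,\Omega\mathbf Z\,{\sf R}$. By the projection theorem,

$${\sf R}\mathbf S{\sf R}=2\,\mathbf I\,(\mathbf I\cdot\mathbf S)/\mathbf I^2-\mathbf S=\Omega\mathbf S+O(a^2/a'),\qquad{\sf R}\mathbf n{\sf R}=\mathbf n+O(a/a').$$

The result is a polynomial of bounded degree in $\mathbf n$, up to a relative error $O(a/a')$. By Eq. (5), the primed line changes it only by a relative amount $O(\sqrt r/a')$.

Finally, $\mathbf Z$ is the $z$ row of a covariant tensor built from $\mathbf S$. Rotating both $\mathbf S$ and $\boldsymbol\sigma_0$ thus rotates the free index. The spherical average of $\Omega$ is $-1/3$, which proves Eq. (11).

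Since ${\cal P}\Phi$ is a contraction, Eq. (11) implies $|\langle O\,\Phi^kO\rangle|\lesssim3^{-k}+\sqrt r/a'$. Since $\Phi$ is an isometry,

$$\Big\|\frac1h\sum_{k<h}\Phi^kO\Big\|\lesssim h^{-1/2}+(\omega r/N)^{1/4}.\tag{12}$$

*Step 2: loss of the anchor.* For $X$ anchored at 0 write $\Phi X=\Psi X+X^\sharp$, where $\Psi X$ is anchored at 0 and $X^\sharp$ is trivial there. Let $X^\circ$ denote the component which is trivial on $[-r,-1]$. Note that $O^\circ=0$.

After site 0 the rank is at most two. The part of $R_0'^{-1}\boldsymbol\sigma_0R_0'$ which is trivial on that site is $2\mathbf S'/\rho'$. Lemma 1(c) therefore gives

$$\|X^\sharp\|\lesssim\frac{\|X\|}{a'},\qquad\|(\Psi X)^\circ\|\le\|X^\circ\|+\frac{C\sqrt r}{a'}\|X\|,\qquad\|(X^\sharp)^\circ\|\lesssim\frac{\|X^\circ\|}{a'}+\frac{\sqrt r}{a'^2}\|X\|.\tag{13}$$

*Step 3: closing the ring.* Let $U'$ be the trace of the primed gates around the ring, and define the seminorm

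$$[X]=\sqrt N\,\|\bar X\,\mathbf 1_{|U'|\ge1/2}\|_2 .$$

By Eqs. (2) and (7), the excluded event has probability $\lesssim e^{-c\omega}$. By Eq. (8) with $p=4$, it contributes $O(e^{-c\omega})$ to $\beta$.

Let $X$ and $X_+$ be anchored at 0 and supported on at most $N/5$ sites. Let $B$ be the sum of the translates of $X$ anchored at $0,\dots,l-1$, where $l\asymp a'^2$. Then $\|B\|=\sqrt l\,\|X\|$.

Split the primed line into $W_1$ on the arc $[-n,l]$, with $n=\lfloor N/3\rfloor$, and $W_2$ on the complement. Put $B_+=\langle W_1^{-1}BW_1\rangle_{\rm aux'}$. Then

$$BU'-U'B_+={\rm tr}_{\rm aux'}\big[W_2W_1(W_1^{-1}BW_1-B_+)\big].$$

By Lemmas 2 and 1(a), this has norm $\lesssim\sqrt{\bar\ell}\,e^{-c\omega}\|B\|$. Here $\bar\ell\ge1$ bounds the mean rank of $B/\|B\|$ after its support has been passed.

We take diagonal elements and divide by $U'$. The operator $B_+$ is the sum of the translates of $\Psi X+X^\sharp$, traced onto the arc. We apply Eq. (4) to the anchored part of each translate, and to the $r$ parts of $X^\sharp$ which are anchored in $[-r,-1]$. The remaining part $(X^\sharp)^\circ$ is bounded by its norm. With Eq. (13), and for $\|X\|\lesssim1$, we obtain

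$$[X-X_+]\lesssim\|\Psi X-X_+\|+\omega\sqrt{r/N}+\sqrt\omega\,\|X^\circ\|+\sqrt{\omega\bar\ell}\,e^{-c\omega}.\tag{14}$$

*Step 4: iteration.* Obtain $X_0$ from $O$, and $X_{k+1}$ from $\Psi X_k$, by discarding Pauli strings of total norm at most $\tau$. By Eq. (13),

$$\|X_k-\Phi^kO\|\lesssim(k+1)(\tau+1/a'),\qquad\|X_k^\circ\|\lesssim k\sqrt r/a' .$$

We sum Eq. (14) over the steps and apply Eqs. (4) and (12) to the average of $X_0,\dots,X_{h-1}$. This gives

$$\beta\lesssim h^{-1/2}+(\omega r/N)^{1/4}+h^2\omega\sqrt{r/N}+h\tau+h\sqrt{\omega\bar\ell}\,e^{-c\omega}+e^{-cr/\xi}.\tag{15}$$

For (i), Eq. (8) allows us to assume that $t=\xi\ln^4N/N$ is small. Choose $r\asymp\xi\ln^2N$, $h\asymp t^{-1/7}$ and $\omega=Ch\ln N$. In each step we let the support grow by $N/(10h)$ sites. Since $\bar\ell\le N$, Lemma 1(a) makes $\tau$ negligible. Eq. (15) then gives $\beta\lesssim t^{1/14}$.

For (ii), fix $h$, $\tau$ and $r/\xi$, and take $\omega=(\ln N)^{1/4}$. Then $r/\rho$ is bounded, so $O$ has bounded mean weight by Lemma 1(b). By induction with Lemma 1(a) and (b), each $X_k$ can be chosen with bounded weight and with a support of $O(a'^2)$ sites. Hence $\bar\ell$ is bounded independently of $N$. Since $r\lesssim N/\ln N$, Eq. (15) gives

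$$\limsup_{N\to\infty}\beta\lesssim h^{-1/2}+h\tau+e^{-cr/\xi},$$

which can be made arbitrarily small. ∎

From now on let

$$\theta=(\xi\ln^4N/N)^{c_1},$$

where $c_1<1/6$ is a sufficiently small positive constant. Lemma 3(i), Eq. (8) and interpolation show that the supremum of $|\zeta_s|$ over a real unit interval satisfies

$$\big\|\sup|\zeta_s|\big\|_3\lesssim\theta\,a\sqrt{\rho/N}.\tag{16}$$

## V. Zeros of the Transfer Matrices as a Network

In this Section we fix an eigenstate in the good event. We define

$$k(\lambda)=\frac1{2\cosh\pi\lambda},\qquad\Pi_s=\Big(\lambda^2+\frac{s^2}4\Big)\Big(\lambda^2+\frac{(s+2)^2}4\Big),$$

$$\mu^0_s=\frac{s(s+2)}{4\pi\Pi_s},\qquad\nu_s^0=\frac{a^2}{\pi\Pi_s}.$$

For $s\ge1$ both densities are $\asymp1/\xi$. We let $\mu^0_0$ be the unit point mass at the origin.

The Fourier transform of $\mu^0_s$ is $[(s+2)e^{-s|p|/2}-se^{-(s+2)|p|/2}]/(2s+2)$. That of $k$ is $1/(2\cosh(p/2))$. Therefore

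$$\nu_s^0=k*(\mu^0_{s-1}+\mu^0_{s+1}).\tag{17}$$

### A. Reality of the Zeros

By Eqs. (2) and (10), $T_s$ has no zeros with $0.2\le|{\rm Im}\,z|\le0.8$ over the region. At any zero $z$ of $T_s$ closer to the real axis, Eq. (2) gives

$$Y_s(z+i/2)=-1.\tag{18}$$

Eq. (10) shows that $|Y_s|\approx1$ on the line ${\rm Im}\,z=1/2$, and that $\ln|Y_s|\le-1$ on the line ${\rm Im}\,z=0.3$. We apply the maximum principle to $\ln|Y_s|$ on a rectangle of length $N^{1/5}$ between these lines. On the vertical sides $\ln|Y_s|\le N^2$, and their harmonic measure is exponentially small. It follows that $|Y_s|<1$ between the lines, except at a negligible distance from the upper one. Hence all zeros with $|{\rm Im}\,z|\le0.2$ have a negligible imaginary part.

For real $\lambda$, Eq. (10) also gives

$$\partial_z\ln Y_s(\lambda+\tfrac i2)\approx-2\pi iN\Big[\nu^0_s+\sum_\pm\frac{q_{s\pm1}}{2\pi\rho_{s\pm1}}\Big],\qquad\partial_\phi\ln Y_s(\lambda+\tfrac i2)\approx i\sum_\pm K_{s\pm1}.\tag{19}$$

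The bracket is $\asymp1/\xi$. The second $z$ derivative is $O(N)$ nearby, because $T_{s\pm1}$ have no zeros close to this line. So the solutions of Eq. (18) near the axis are simple and at least $c/N$ apart. The zeros of $T_s$ come in conjugate pairs, and hence they are real and simple.

We call these zeros $\lambda_j$ the *holes* of level $s$. Let $\mu_s$ assign the mass $1/N$ to each hole in the region, and put

$$\mu_0=\mu_0^0,\qquad\delta\mu_s=\mu_s-\mu^0_s,\qquad f_s(\lambda_j)=N\,\partial_\phi\lambda_j,\qquad f_0=0 .$$

Differentiating Eq. (18) shows that $f_s(\lambda_j)$ is $N$ times minus the ratio of the $\phi$ and $z$ derivatives in Eq. (19). In particular, $f$ is polynomially bounded.

### B. Kirchhoff's Law

Let $0<d\le0.3$. Let $\psi$ be holomorphic and polynomially bounded for $|{\rm Im}\,z|\le1/2-d$, and negligible outside the region. Define

$$\{\psi,h\}=\frac1{2\pi}\sum_\pm\int_{{\rm Im}\,\lambda=\pm d}\psi(\lambda\mp\tfrac i2)\,h(\lambda)\,d\lambda .$$

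We integrate $\psi\,\partial_z\ln T_s$ and $\psi\,\partial_\phi\ln T_s$ around the holes and insert Eq. (10). The result is

$$\int\psi\,d\delta\mu_s\approx\{\psi,q_s/\rho\},\qquad\int\psi f_s\,d\mu_s\approx\{\psi,K_s\}.\tag{20}$$

In the first relation we have moved the $q$-independent term to the real axis. There it equals $(z-i)/[(z-i/2)^2+a^2]$, whose imaginary part is $-\pi\mu^0_s$.

The vertical sides of the contour are chosen at a distance at least $1/(4N)$ from all zeros. There $\partial_z\ln T_s$ is polynomially bounded. To see the same for $\partial_\phi\ln T_s$, subtract its poles in a longer rectangle. What remains is polynomially bounded on the horizontal sides and at most $e^{N^2}$ on the vertical ones. The maximum principle for the logarithm of its modulus, used as above, gives a polynomial bound in the middle.

For $\psi=k(\lambda-\cdot)$, the two contours in Eq. (20) enclose a single pole. Thus, for $|{\rm Im}\,\lambda|\le0.26$,

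$$k*\delta\mu_s\approx\frac{q_s}{2\pi\rho},\qquad k*(f_s\mu_s)\approx\frac{K_s}{2\pi}.\tag{21}$$

This has four consequences.

*Density of the holes.* We have $k*\mu_s\asymp1/\xi$ on the real axis. Hence unit intervals have mass $\lesssim1/\xi$, and intervals of a fixed large length have mass $\gtrsim1/\xi$. By Eq. (21), also $\epsilon_{0.26}\lesssim1$.

*Mean value property.* Put $\nu_s=k*(\mu_{s-1}+\mu_{s+1})$. Up to negligible errors, Eqs. (19) and (21) show that $f_s$ is the restriction to the holes of

$$f_s(z)=\frac1{\nu_s(z)}\sum_\pm\int k(z-\lambda')f_{s\pm1}(\lambda')\,d\mu_{s\pm1}(\lambda').\tag{22}$$

We use this formula to extend $f_s$ to $|{\rm Im}\,z|\le0.49$. In this strip ${\rm Re}\,k(z)\asymp|k(z)|\asymp k({\rm Re}\,z)$, so that $|\nu_s|\asymp1/\xi$.

*Network.* For families $F_s,g_s$ with $F_0=g_0=0$, put $\nabla F=F_s(\lambda)-F_{s+1}(\lambda')$ and

$${\cal Q}(F,g)=\sum_{s\ge0}\iint k(\lambda-\lambda')\,\nabla F\,\nabla g\;d\mu_s(\lambda)\,d\mu_{s+1}(\lambda').$$

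This is the energy form of a network with positive conductances, grounded at level zero. Eq. (22) says that ${\cal Q}(f,g)\approx0$ for every polynomially bounded $g$ which is negligible outside the region.

*Current.* For $s=1$, Eq. (5) gives ${\cal E}_n(S^z)=\sigma_{-1}^z/2+\lambda j_{-2}/2+O(\lambda^2)$. Hence $\bar{\cal J}=2N\,\partial_\lambda K_1(0)$. By Eq. (21),

$$\bar{\cal J}\approx-4\pi N\int k'f_1\,d\mu_1 .\tag{23}$$

## VI. Current of a Typical Eigenstate

All random variables in this Section are restricted to the good event, and negligible errors are suppressed. Since $|\bar{\cal J}|\le2N$, the complement does not matter.

A superscript 0 on a form means that $\mu$ is replaced by $\mu^0$. A prefix $\delta$ denotes the difference between the actual and this averaged form.

### A. Decomposition

The averaged network has two explicit solutions,

$$f^0_s=\tfrac43\Pi_s,\qquad V_s=-\Pi_s'/\Pi_s\qquad(s\ge1).$$

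Since $f_s^0\mu_s^0=s(s+2)/3\pi$, the function $f^0$ solves the averaged Eq. (22), and ${\cal Q}^0(f^0,\cdot)=0$. Differentiating Eq. (17) shows that ${\cal Q}^0(F,V)=\int k'F_1\,d\mu_1^0$.

Take a smooth function of $\xi/\xi_*$ which is 1 on $[0,1]$ and 0 on $[2,\infty)$. Let $\chi_s(\lambda)$ be its convolution in $\lambda$ with a normalized Gaussian of unit width. Then $\chi$ is entire and even in $\lambda$. Its first and second derivatives in $(\lambda,a)$ are $O(1/a)$ and $O(1/a^2)$, and they are negligible outside the shell $\xi\asymp\xi_*$.

Define

$${\cal F}(F)={\cal Q}(F,\chi V)-\int k'F_1\,d\mu_1,\qquad u=f-mf^0 .$$

By Eq. (23) and the network equation, $\bar{\cal J}=4\pi N{\cal F}(f)$. By parity, ${\cal F}^0(f^0)=0$.

We split ${\cal F}(f^0)$ into a part $\sum_s\int\psi_s\,d\delta\mu_s$ linear in $\delta\mu$ and a quadratic part ${\cal F}^{(2)}$. For $s\ge2$,

$$\psi_s(\lambda)=\sum_\pm\int k(\lambda-\lambda')\,\nabla f^0\,\nabla(\chi V)\,\mu^0_{s\pm1}(\lambda')\,d\lambda',$$

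with the differences taken between $(s,\lambda)$ and $(s\pm1,\lambda')$. For $s=1$, the term with level zero is replaced by $f^0_1\,(k\chi_1V_1-k')$. Thus

$$\bar{\cal J}=M{\cal V}+4\pi N\big[m{\cal F}^{(2)}+\delta{\cal F}(u)+{\cal F}^0(u)\big],\qquad{\cal V}=4\pi\sum_s\{\psi_s,q_s/\rho\}.\tag{24}$$

We show that the last three terms have $L^2$ norm $o(\sqrt{\ln N})$.

### B. Fluctuations of the Conductances

Below, $\sum$ runs over the pairs $(s,x)$ in the region with integer $x$. For every $X\ge1$,

$$\sum_{X\le\xi\le2X}\frac1\rho\lesssim\sum_{a\lesssim\sqrt X}(a\sqrt X)^{-1/2}\lesssim1 .\tag{25}$$

Consequently $\sum\theta/\rho\lesssim(\ln N)^{3c_1}$.

Let the *box* at $x$ be the set $|{\rm Re}\,z-x|\le1$, $|{\rm Im}\,z|\le0.45$. Let $\partial F(s,x)$ be the supremum of $|F_s(z)-F_{s'}(z')|$ over $z,z'$ in this box and $s'=s,s+1$. For $s=1$ we add $\sup|F_1|$, which accounts for the edges to level zero. The explicit functions satisfy

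$$\partial f^0\lesssim a\xi,\qquad\partial(\chi V)\lesssim\frac1{a\sqrt\rho}.$$

A star denotes convolution in $x$ with $e^{-|x|}$. It preserves all our moment bounds and weighted $\ell^2$ bounds.

Write

$$\delta(\mu_s\otimes\mu_{s+1})=\delta\mu_s\otimes\mu_{s+1}+\mu_s^0\otimes\delta\mu_{s+1},$$

and apply Eq. (20) with $d=0.05$ to the factor $\delta\mu$. A difference $\nabla F$ between boxes $x$ and $x'$ is at most $Ce^{|x-x'|}(\partial F)^*(s,x)$, while $k$ decays as $e^{-\pi|x-x'|}$. With $\epsilon=\epsilon_{0.05}$ we get

$$|\delta{\cal Q}(F,g)|\lesssim\sum\xi^{-2}\,\epsilon\,(\partial F)^*(\partial g)^*.\tag{26}$$

The term with $k'$ in $\delta{\cal F}$ obeys the same bound with $\partial g$ replaced by $1/(a\sqrt\rho)$. By Eq. (9), $\|\epsilon\|_6\lesssim\sqrt{\xi/N}$.

For ${\cal F}^{(2)}$ we apply Eq. (20) in both variables with $d=0.26$. The argument of $k$ then has imaginary part at most $0.48$ in modulus.

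Eq. (9) with $p=5/2$, together with $\epsilon_{0.26}\lesssim1$, gives $\|\epsilon_{0.26}\|_{9/2}\lesssim(\xi/N)^{5/18}$. Also $\|m\|_{18}\lesssim N^{-1/2}$. By Hölder's inequality and Eq. (25),

$$\|Nm{\cal F}^{(2)}\|_2\lesssim\sqrt N\sum\frac{(\xi/N)^{5/9}}{\xi\sqrt\rho}\le\sum\frac{(\xi/N)^{1/18}}\rho\lesssim1.\tag{27}$$

### C. Energy Estimate

On the real axis, Eqs. (10), (21) and (22) give

$$|u_s|\lesssim\xi\sum_\pm\Big(|\zeta_{s\pm1}|+|m|\,a^2\xi\,\frac{|q_{s\pm1}|}\rho\Big).\tag{28}$$

Let $u^\#(s,x)$ be the sum, over the boxes $x'$ on the levels $s-1,\dots,s+2$, of $e^{-|x-x'|}$ times the maximum of $|u|$ on their holes. By Eqs. (9) and (16),

$$\|u^\#\|_3\lesssim\theta\,a\,\xi\sqrt{\rho/N}.$$

The function $u$ satisfies Eq. (22) with an additional term $m\eta_s$ on the right, where

$$\eta_s(z)=\frac1{\nu_s(z)}\sum_\pm\int k(z-\lambda')\,[f^0_{s\pm1}(\lambda')-f_s^0(z)]\,d\delta\mu_{s\pm1}(\lambda').$$

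The bounds on the masses give $|\eta_s|\lesssim a\xi$ for $|{\rm Im}\,z|\le0.49$. On the real axis, Eqs. (9) and (20) give $\|\eta_s\|_6\lesssim a\xi\sqrt{\xi/N}$. Let $\eta^\#$ be the supremum of $|\eta|$ over the box on the levels $s$ and $s+1$. By interpolation, $\|\eta^\#\|_6\lesssim\theta a\xi$ if $c_1$ is small enough.

We introduce the holomorphic weight $w=\sqrt{N/\theta}\,/\rho$. Let $\tilde\chi$ be a cutoff like $\chi$, with $100\xi_*$ in place of $\xi_*$. Put

$$\tilde w=w\tilde\chi,\qquad v=\tilde wu,\qquad y=w\big[u^\#/a+|m|(\eta^\#+\epsilon a\xi)\big].$$

Then $\partial\tilde w\lesssim w/a$ and $\|y\|_3\lesssim\xi\sqrt{\theta/\rho}$. Therefore

$$\Big\|\sum\xi^{-2}y^2\Big\|_{3/2}\lesssim\sum\theta/\rho.\tag{29}$$

The function $v$ satisfies Eq. (22) up to an error $O(y)$. Let $z$ be in the box at $x$, and let $\lambda$ be a hole of level $s$ at a bounded distance from $x$. Since $|k(z-\lambda')|\lesssim k(\lambda-\lambda')$, Cauchy–Schwarz gives

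$$|v_s(z)-v_s(\lambda)|^2\lesssim\xi\sum_\pm\int k(\lambda-\lambda')\,|v_s(\lambda)-v_{s\pm1}(\lambda')|^2\,d\mu_{s\pm1}(\lambda')+y^2 .$$

We compare the levels $s$ and $s+1$ through one hole on each, and average over these holes. They have mass $\gtrsim1/\xi$, so

$$\sum\xi^{-2}(\partial v)^2\lesssim{\cal Q}(v,v)+\sum\xi^{-2}y^2.\tag{30}$$

On an edge whose ends carry the values $u$ and $u'$, one has

$$(\nabla v)^2=\nabla u\,\nabla(\tilde w^2u)+(\nabla\tilde w)^2uu' .$$

The second term contributes $\lesssim\sum\xi^{-2}y^2$ to ${\cal Q}(v,v)$. For the first term, ${\cal Q}(f,\cdot)=0$ and ${\cal Q}^0(f^0,\cdot)=0$ give

$${\cal Q}(u,\tilde w^2u)=-m\,\delta{\cal Q}(f^0,\tilde w^2u).$$

Since $\partial(\tilde wv)\lesssim w(\partial v+y)$, Eq. (26) bounds this by $C\sum\xi^{-2}y\,(\partial v+y)^*$. By Cauchy–Schwarz we can absorb $\partial v$ into the left side of Eq. (30). Thus

$$\sum\xi^{-2}(\partial v)^2\lesssim\sum\xi^{-2}y^2.\tag{31}$$

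Where $\chi$ is not negligible, $\tilde w\approx w$ and hence $\partial u\lesssim(\partial v+y)/w$. Eqs. (26) and (31) now yield

$$N|\delta{\cal F}(u)|\lesssim\Big(\sum\xi^{-2}y^2\Big)^{1/2}\Big(\sum\frac{N\epsilon^2}\xi\,\frac\theta\rho\Big)^{1/2}.$$

We estimate the first factor in $L^3$ by Eq. (29), and the second in $L^6$. Since $c_1<1/6$,

$$\|N\,\delta{\cal F}(u)\|_2\lesssim\sum\theta/\rho\lesssim(\ln N)^{3c_1}=o(\sqrt{\ln N}).\tag{32}$$

### D. Contribution of the Cutoff

By symmetry of the form, ${\cal F}^0(u)=\sum_s\int u_s\,g_s\,\mu_s^0\,d\lambda$, where

$$g_s(\lambda)=\sum_\pm\int k(\lambda-\lambda')\big[(\chi V)_s(\lambda)-(\chi V)_{s\pm1}(\lambda')\big]\,d\mu^0_{s\pm1}(\lambda')-\delta_{s1}k'(\lambda).$$

Without the cutoff this expression vanishes. Hence $g$ is negligible outside the shell $\xi\asymp\xi_*$.

Inside the shell we expand $\chi$ to second order. The first-order terms cancel up to the relative variation $O(1/a)$ of $\mu^0$. This gives $|g|\lesssim1/(\xi a^2\sqrt\rho)$.

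By Eq. (28), $\|u_s(\lambda)\|_2\lesssim\tilde\beta\,a\xi\sqrt{\rho/N}$. Here $\tilde\beta$ is $\sqrt{\xi/N}$ plus the values of $\beta$ on the two neighboring levels. Therefore

$$\|N{\cal F}^0(u)\|_2\lesssim\sqrt{N/\xi_*}\;\sum_s\int_{\xi\asymp\xi_*}\frac{\tilde\beta}\rho\,d\lambda .$$

Counting as in Eq. (25), the part of the shell with $\rho>\kappa'a^2$ contributes $O(\kappa'^{-1/2})$ to the sum. On the remaining part $\tilde\beta\to0$ by Lemma 3(ii). Since $\kappa'$ is arbitrary,

$$\|N{\cal F}^0(u)\|_2=o(\sqrt{\ln N}).\tag{33}$$

Eqs. (24), (27), (32) and (33) prove that

$$\|\bar{\cal J}-M{\cal V}\|_2=o(\sqrt{\ln N}).\tag{34}$$

### E. Value of the Constant

It remains to compute $\mathbb E\,\bar{\cal J}M{\cal V}$. By Sec. III B, the charges are diagonal up to negligible errors. We may thus replace $\bar{\cal J}$ by ${\cal J}$ and take a trace.

Since $j_x(\sigma_x^z+\sigma_{x+1}^z)=0$, the operator ${\cal J}M$ consists only of strings of weight three. By Eq. (5), the part of $\sum_x\boldsymbol\sigma_x\cdot{\cal E}_n(\mathbf S)$ of weight three is

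$$\frac{\lambda\gamma}\rho\sum_{x_1<x_2<x_3}(1-1/\rho)^{x_3-x_1-2}\;\boldsymbol\sigma_{x_3}\cdot(\boldsymbol\sigma_{x_1}\times\boldsymbol\sigma_{x_2}),\qquad x_3-x_1\le n .$$

The bond current can sit on $(x_1,x_2)$ or on $(x_2,x_3)$. In each case the overlap with $j\,\sigma^z/2$ is 1, and the remaining distance sums to $\rho$. Therefore

$$\mathbb E\,\bar{\cal J}Mq_s\approx2\lambda\gamma=\frac{s(s+2)\lambda}{3\rho}.$$

We insert this into Eq. (24) and move the contours to $d=1/2$. This gives

$$\mathbb E\,\bar{\cal J}M{\cal V}\approx4\pi\sum_s\int\psi_s\,r_s\,d\lambda,$$

where

$$r_s=\frac1\pi\,{\rm Re}\,\frac{s(s+2)(\lambda-i/2)}{3[(\lambda-i/2)^2+a^2]^2}=\frac{4a^2\lambda}{3\pi\rho^2}+O(a\rho^{-3/2}).$$

Where $\chi\approx1$, we expand $\psi_s$ in gradients. The leading terms are $f^0\simeq\frac43\rho^2$, $V\simeq-4\lambda/\rho$ and $\mu^0\simeq a^2/\pi\rho^2$. The kernel has $\int k=1/2$ and $\int\lambda^2k=1/8$, and $a$ changes by $1/2$ per level. Hence

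$$\psi_s=\frac{\mu_s^0}4\big(\partial_\lambda f^0\,\partial_\lambda V+\partial_af^0\,\partial_aV\big)+O(a\rho^{-3/2})=\frac{16a^2\lambda}{3\pi\rho^2}+O(a\rho^{-3/2}).$$

The resulting errors in $\psi_sr_s$ are $O(a^3/\rho^3)$, which is summable. In the cutoff shell $|\psi_sr_s|\lesssim1/\rho$, which contributes $O(1)$ by Eq. (25).

We replace $\sum_s$ by $2\int da$, again with an error $O(1)$. In polar coordinates $\lambda+ia=\varrho e^{i\varphi}$, the condition $\xi\le\xi_*$ reads $\varrho\le\sqrt{\xi_*}\sin\varphi$. Thus

$$\mathbb E\,\bar{\cal J}M{\cal V}=\frac{512}{9\pi}\,\ln\sqrt{\xi_*}\int_0^\pi\cos^2\!\varphi\,\sin^4\!\varphi\,d\varphi+O(1)=\frac{16}9\ln N+O(\ln\ln N),$$

where the angular integral equals $\pi/16$.

By Eq. (34),

$$\|\bar{\cal J}\|_2^2=\frac{16}9\ln N+O(\ln\ln N)+\|\bar{\cal J}\|_2\cdot o(\sqrt{\ln N}).$$

Hence $\|\bar{\cal J}\|_2^2=(16/9+o(1))\ln N$. Together with Eqs. (3) and (34), this proves the Theorem. ∎

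## VII. Summary and Conclusion

We have determined the long-time slope of the diffusion constant of the finite Heisenberg ring at infinite temperature,

$$D_N=\Big(\frac49+o(1)\Big)J^2\,\frac{\ln N}N .$$

To this end we have shown that the response of the transfer matrix zeros to a flux is a potential on a network. The magnetization fixes the size of this potential. The current arises from left–right asymmetric fluctuations of the conductances. Each dyadic range of auxiliary spins up to about $\sqrt N$ contributes equally to its variance, which explains the logarithm.

The result replaces the window between $1/N$ and $N^{-2/3+o(1)}$ by an exact asymptotic law. It also shows that the Mazur bound built from the magnetization times the quasi-local charges is asymptotically saturated. Moreover, it indicates why a linear extrapolation in $1/N$ from small rings can suggest a nonzero limit. The leading term in Eq. (1) is about $0.067J^2$ at $N=20$, and it falls to the extrapolated value $0.025J^2$ discussed in Ref. [1] only near $N=80$.

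We have not determined the subleading term, which is needed for a quantitative fit at such sizes. The proof is also restricted to the isotropic point and to infinite temperature. Since the fusion relation holds for every anisotropy, a natural next step is the coefficient of the finite-size Drude weight in the easy-axis chain.

## References

1. R. Steinigeweg and J. Gemmer, Phys. Rev. B **80**, 184402 (2009); arXiv:0906.4457.
2. F. Heidrich-Meisner, A. Honecker, D. C. Cabra, and W. Brenig, Phys. Rev. B **68**, 134436 (2003).
3. X. Zotos, Phys. Rev. Lett. **82**, 1764 (1999); J. Benz, T. Fukui, A. Klümper, and C. Scheeren, arXiv:cond-mat/0502516.
4. J. Herbrych, P. Prelovšek, and X. Zotos, arXiv:1107.3027; R. J. Sánchez and V. K. Varma, arXiv:1704.04273.
5. B. Bertini *et al.*, Rev. Mod. Phys. **93**, 025003 (2021).
6. J. M. P. Carmelo, T. Prosen, and D. K. Campbell, arXiv:1407.0732; J. M. P. Carmelo and T. Prosen, arXiv:1611.08582.
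7. E. Ilievski, J. De Nardis, M. Medenjak, and T. Prosen, Phys. Rev. Lett. **121**, 230602 (2018); S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. **122**, 127202 (2019); S. Gopalakrishnan, R. Vasseur, and B. Ware, Proc. Natl. Acad. Sci. U.S.A. **116**, 16250 (2019).
8. K. Takasan, arXiv:2612.51189, and Refs. 26 and 27 therein.
9. X. Zotos, F. Naef, and P. Prelovšek, Phys. Rev. B **55**, 11029 (1997). For quadratic charges see also T. Prosen, Phys. Rev. E **89**, 012142 (2014), and M. Medenjak, C. Karrasch, and T. Prosen, Phys. Rev. Lett. **119**, 080602 (2017).
10. E. Ilievski, M. Medenjak, and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015).
11. A. Klümper and P. A. Pearce, Physica A **183**, 304 (1992); D. Volin, arXiv:1003.4725; E. Ilievski, E. Quinn, J. De Nardis, and M. Brockmann, arXiv:1512.04454. For recent work on the string hypothesis, not used here, see arXiv:2612.46352.
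12. W. Kohn, Phys. Rev. **133**, A171 (1964); H. Castella, X. Zotos, and P. Prelovšek, Phys. Rev. Lett. **74**, 972 (1995).
13. A. N. Kirillov and N. Yu. Reshetikhin, J. Phys. A **20**, 1565 (1987); A. Kuniba, T. Nakanishi, and J. Suzuki, J. Phys. A **44**, 103001 (2011).
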